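\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{knownthm}{Theorem}
\renewcommand{\theknownthm}{\Alph{knownthm}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tH}{\widetilde H}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\title{The Sharp Uniqueness Threshold for the Isotropic $L_p$ Minkowski Problem in High Dimensions}
\author{Claude}
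\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, to leading order in the dimension, how far uniqueness for the isotropic $L_p$ Minkowski problem in $\R^n$ extends below the affine exponent $p=-n$. The threshold is $p=-n-(\kappa+o(1))\sqrt{n\log n}$, where $\kappa=\min_{t>0}2t/\log(1+t^2)=2.485\ldots$. Between the threshold and $-n$ the unit ball is the only solution, with no assumption of symmetry or closeness to the ball. Below the threshold there are nonround solutions. The same threshold governs closed self-similar solutions of flows by small powers of the Gauss curvature. The proof combines the integral identity of the broken affine symmetry with entropy estimates for the polar body.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the isotropic $L_p$ Minkowski problem
\begin{equation}\label{eq:main}
\det(\nabla^2h+hI)=h^{p-1}\quad\text{on }S^{n-1}
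\end{equation}
in the supercritical range
\[
p=-n-q,\qquad q>0.
\]
A solution is a positive smooth function with $\nabla^2h+hI>0$. It is the support function of a convex body $K\subset\R^n$ whose boundary shrinks homothetically under the flow by the power $1/(n+1+q)$ of the Gauss curvature. Equivalently, a multiple of $h^{2+q/n}$, with $h$ extended homogeneously, solves $\det D^2u=|x|^q$. The unit ball $h\equiv1$ is always a solution.

The question whether it is the only one goes back to Firey \cite{Firey}. Brendle, Choi and Daskalopoulos \cite{BCD} proved uniqueness for $-n<p<1$. At $p=-n$ the equation is invariant under $SL(n)$ and the solutions are ellipsoids. Ivaki and Milman \cite{IM} gave a spectral proof for $-n\le p\le-1$.

In the plane, Andrews \cite{And} showed that uniqueness for $q>0$ holds exactly when $q\le5$. In every dimension, Du, Liu and Lu \cite{DLL} found nonround solutions for $q>n+3$, where the ball becomes unstable to cubic harmonics. Other constructions are given in \cite{AR,LL,Bif}. Du \cite{Du} proposed $0<q<n+3$ as the range of uniqueness.

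For $n\ge3$, Wan \cite{Wan} proved uniqueness under a spectral assumption on the solution, and Hu and Ivaki \cite{HI} proved it for unconditional bodies when $q\le1$. For general solutions the closest results are those of Liu and Lu \cite{LL} and Rajpal \cite{Raj}. They give uniqueness for $q$ below a small constant depending on $n$.

We find the transition for large $n$. Set
\begin{equation}\label{eq:kappa}
\kappa=\min_{t>0}\frac{2t}{\log(1+t^2)}=2.485\ldots.
\end{equation}
Our first theorem is the uniqueness statement.

\begin{theorem}\label{thm:unique}
For every $\beta\in(0,\kappa)$ there exists $n_0$ such that, if
\[
n\ge n_0,\qquad 0<q\le\beta\sqrt{n\log n},
\]
then $h\equiv1$ is the only solution of \eqref{eq:main}.
\end{theorem}

The second theorem shows that the constant cannot be improved.

\begin{theorem}\label{thm:nonunique}
For every $\beta>\kappa$ there exists $n_0$ such that, if
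\[
n\ge n_0,\qquad q\ge\beta\sqrt{n\log n},
\]
then \eqref{eq:main} has a nonconstant solution with the symmetries of the cube.
\end{theorem}

Thus the infimum of the exponents $q>0$ admitting a nonround solution is $(\kappa+o(1))\sqrt{n\log n}$. For large $n$, uniqueness holds on only a small part of the interval $0<q<n+3$. In particular, the set of exponents with uniqueness is not both open and closed in that interval, contrary to a statement in \cite{Du}. We do not determine the threshold in any fixed dimension $n\ge3$.

Our starting point is the method of Cheng, Li and Zhang \cite{CLZ} for Liouville systems with small singular exponents. There a power weight breaks a noncompact symmetry and leaves, in the corresponding integral identity, a term proportional to the exponent. They divide by the exponent and use the result both to exclude concentration and to remove the neutral directions of the unweighted problem. Here the weight is $|x|^q$ and the broken group is $SL(n)$. The identity is of the Kazdan--Warner type found by Chou and Wang \cite{CW}. After division by $q$ it says that the cone-volume measure is isotropic, a condition that also appears in \cite{AR}. We use it for the same two purposes. Since our small parameter is $q/n$ and the dimension grows, compactness must be replaced by estimates.

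The proof measures the distance to the ball by one number $\eps\in[0,1]$. After an affine normalization, a log-concave measure attached to the polar body $K^*$ is within entropy about $\sqrt n\,\eps$ of the Gaussian, apart from a few directions. This error is shared among $n$ directions. Most marginals are therefore Gaussian up to $\sqrt{\log n}$ standard deviations, and by log-concavity they decay at that exponential rate afterwards. The cone-volume measure can leave the unit sphere only along a small family of spikes of $K^*$. Isotropy forces most spikes to point in good directions. A spike of height $t$ then costs $t\sqrt{n\log n}$ in volume and gains $\frac q2\log(1+t^2)$ from the weight. This comparison produces \eqref{eq:kappa} and leads to $\eps=0$.

Several tools come from other work. The position vector is used as a test function as in \cite{IM}. The treatment of the Hessian follows the theory of moment measures; see \cite{Fat}. The description of a measure by few spikes is modelled on \cite{Eld,ELS}. The variational scheme for Theorem~\ref{thm:nonunique} is that of \cite{DLL}.

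Section~\ref{sec:prelim} lists the results that we quote. Section~\ref{sec:identities} proves the integral identities and defines $\eps$. Section~\ref{sec:gauss} compares the body and its polar with the Gaussian measure. Section~\ref{sec:spikes} estimates the cost of a spike. Section~\ref{sec:proofs} proves the two theorems.

\section{Preliminary results}\label{sec:prelim}

\subsection{Notation}

Except in the proof of Theorem~\ref{thm:nonunique}, we fix $\beta<\kappa$ and $\eta\in(0,1/100)$ with $\beta<(1-2\eta)\kappa$. We assume that $n$ is large and $0<q\le\beta\sqrt{n\log n}$. Constants $c,C$ depend at most on $\beta$ and $\eta$. We write $a\lesssim b$ for $a\le(\log n)^Cb$, and $a=\tO(b)$ for $|a|\lesssim b$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$. All estimates are uniform over $q$ and over solutions.

The unit ball is $\B$, its volume is $\omega_n$, and $\sigma$ is the uniform probability on $S^{n-1}$. The standard Gaussian measure is $\gamma$, and $g$ has law $\gamma$. We write $v_e=v\cdot e$. Differential entropy is $\Ent$, relative entropy is $D$, and $W_2$ is the quadratic transport distance. The logarithmic Laplace transform of $\nu$ is $\Lambda_\nu$. By the Gibbs inequality its Legendre transform satisfies
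\begin{equation}\label{eq:gibbs}
\Lambda_\nu^*(\text{barycenter of }\nu')\le D(\nu'\|\nu).
\end{equation}

We use freely the Gaussian logarithmic Sobolev inequality, Sudakov's inequality, and Talagrand's inequality for $\gamma$ and $\sigma$ \cite{OV}. We also use the following standard facts \cite{BGVV}. A centered log-concave variable $t$ with variance one has density at most one, $\E t^4\le C$ and $\E t_+^2\ge c$. A centered convex body with covariance $I$ lies between $\B$ and $(n+1)\B$.

\subsection{Log-concave measures}

\begin{knownthm}[Klartag \cite{Kla}]\label{thm:kls}
If $\nu$ is a log-concave probability in dimension at most $n$ with covariance $\Sigma$, then
$\Var_\nu f\le C\log n\int\Sigma\nabla f\cdot\nabla f\,d\nu$.
\end{knownthm}

As usual, a Poincar\'e inequality with constant $C_P$ implies that a $1$-Lipschitz function deviates by $t$ from its median with probability at most $Ce^{-ct/\sqrt{C_P}}$.

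\begin{knownthm}[Eldan--Lehec \cite{EL}, Bizeul--Klartag \cite{BK}]\label{thm:bk}
If $W$ is a centered log-concave vector in $\R^n$ with covariance $I$ and $\mathcal A\subset\R^n$ is finite, then
\[
\E\max_{a\in\mathcal A}g\cdot a\lesssim\E\max_{a\in\mathcal A}W\cdot a\lesssim\E\max_{a\in\mathcal A}g\cdot a.
\]
\end{knownthm}

The result is stated there for gauges. Our form follows by translating $\mathcal A$ so that it contains the origin.

\begin{knownthm}[Paouris; see \cite{ALLOPT}]\label{thm:paouris}
If $W$ is log-concave and $m\ge1$, then
$(\E|W|^m)^{1/m}\le C\E|W|+C\sup_{|e|=1}(\E|W_e|^m)^{1/m}$.
\end{knownthm}

\begin{knownthm}[Artstein-Avidan--Klartag--Milman \cite{AKM}]\label{thm:santalo}
If $f_1,f_2\ge0$ satisfy $f_1(y)f_2(x)\le e^{-x\cdot y}$ and $f_1$ is log-concave with barycenter zero, then $\int f_1\int f_2\le(2\pi)^n$.
\end{knownthm}

\begin{knownthm}[E.~Milman \cite{Mil}]\label{thm:milman}
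Let $\lambda$ be the uniform probability on a convex body and $0<v\le1/16$. Suppose that the $r$-neighborhood of every set of measure at least $1/2$ has measure at least $1-v$. Then every set $S$ with $\lambda(S)\le v$ has boundary measure
$\lambda^+(S)\ge cr^{-1}\log(1/v)\lambda(S)$.
\end{knownthm}

This is the main theorem of \cite{Mil} at the level $v$, combined with concavity of the isoperimetric profile.

The next lemma is a form of the stability results in \cite{FIL,Mik}.

\begin{lemma}\label{lem:fil}
If $\nu$ is centered and log-concave, with Poincar\'e constant at most $C_P$ where $C_P\ge1$, then
\[
W_2^2(\nu,\gamma)\le C_P\bigl(2D(\nu\|\gamma)-W_2^2(\nu,\gamma)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\nu_t=f_t\gamma$ be the Ornstein--Uhlenbeck evolution, with relative entropy $D_t$ and relative Fisher information $I_t=-D_t'$. Each $\nu_t$ is centered and has Poincar\'e constant at most $C_P$. Hence $\nabla\log f_t$ has $\nu_t$-mean zero, and with $\theta=1+1/C_P$,
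\[
I_t'=-2I_t-2\int\|\nabla^2\log f_t\|_{HS}^2\,d\nu_t\le-2\theta I_t.
\]
Thus $I_t\ge2\theta D_t$. By \cite{OV}, $W_2(\nu,\gamma)\le\int_0^\infty\sqrt{I_t}\,dt\le\sqrt{2D_0/\theta}$.
\end{proof}

\section{Integral identities}\label{sec:identities}

Let $h$ be a solution. Let $V$ be the normalized cone-volume measure,
\[
dV\propto h\det(\nabla^2h+hI)\,d\sigma\propto h^{-n-q}\,d\sigma,
\]
and let $\E$ denote its expectation. We multiply $h$ by a constant so that $\E h^2=1$. Equation \eqref{eq:main} then holds up to a constant factor, and we must prove that $h$ is constant. For $\xi\in S^{n-1}$ set
\[
w=h\xi,\qquad z=\nabla h,\qquad x=w+z\in\partial K,\qquad y=\xi/h\in\partial K^*.
\]

Extend $h$ with degree one and put $H=D^2(h^2/2)$. Functions on the sphere are extended with degree zero, and their derivatives are evaluated at $y$. Define
\[
Lf=\tr(H^{-1}D^2f),\qquad\Gamma(f)=H^{-1}Df\cdot Df.
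\]
This is the Hilbert--Brunn--Minkowski operator. It is symmetric in $L^2(V)$, and the local Brunn--Minkowski inequality \cite[Lemma~3.1]{IM} reads
\begin{equation}\label{eq:lbm}
-\E fLf=\E\Gamma(f)\ge(n-1)\Var f.
\end{equation}
Since $Hy=x$ and $y\cdot Df=0$, the function $hf$ satisfies
\begin{equation}\label{eq:hf}
\tr(H^{-1}D^2(hf))=Lf+(n-1)f,\qquad H^{-1}D(hf)\cdot D(hf)=\Gamma(f)+f^2.
\end{equation}
The equation becomes
\begin{equation}\label{eq:logdet}
\log\det H=q\log|\cdot|-q\log h+\text{const}\quad\text{on }\R^n\setminus\{0\}.
\end{equation}

The first identity is the one obtained by dividing by the exponent.

\begin{lemma}\label{lem:iso}
We have $\E y=0$ and
\begin{equation}\label{eq:iso}
\E\,\xi\otimes\xi=I/n.
\end{equation}
Moreover, for every unit vector $e$,
\begin{equation}\label{eq:second}
(n+q-2)\E w_ez_e=1-n\E w_e^2.
\end{equation}
\end{lemma}

\begin{proof}
The divergence theorem on $K$ gives $\E y=0$ and $\E x_ey_e=1/n$. Hence $\E y_ez_e=1/n-\E\xi_e^2$. On the sphere,
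\[
\int\xi_e\,e\cdot\nabla f\,d\sigma=\int(n\xi_e^2-1)f\,d\sigma.
\]
For $f=h^{-n-q}$ this gives $-(n+q)\E y_ez_e=n\E\xi_e^2-1$, that is, $q(n\E\xi_e^2-1)=0$. Division by $q$ proves \eqref{eq:iso}. The choice $f=h^{2-n-q}$ proves \eqref{eq:second}.
\end{proof}

Put $M=\E H$ and $Q_e=\tr\bigl((H^{-1}\partial_eH)^2\bigr)\ge0$.

\begin{lemma}\label{lem:moments}
We have $\E H^{-1}=n\E\,y\otimes y$ and $(n-1+q)\E x=q\E w$. For every unit vector $e$,
\begin{align}
M_{ee}&=n\E x_e^2+q\E x_ez_e=1+(n+2)\E x_ez_e+(q-2)\E z_e^2,\label{eq:M}\\
\E Q_e&=q\bigl((n-2)\E x_ez_e+q\E z_e^2\bigr).\label{eq:Q}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:hf}, $Ly_e=-(n-1)y_e$ and $\Gamma(y_e)=(H^{-1})_{ee}-y_e^2$. This gives the first formula. Differentiating \eqref{eq:logdet} once and using $hx_e=\partial_e(h^2/2)$, we obtain
\[
Lx_e+(n-1)x_e=-qz_e,\qquad\Gamma(x_e)=H_{ee}-x_e^2.
\]
These give $\E x$ and the first equality in \eqref{eq:M}. The second follows by inserting $w=x-z$ in \eqref{eq:second}. Differentiating \eqref{eq:logdet} twice gives
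\[
LH_{ee}=Q_e+q(h^2-2w_e^2)-q(H_{ee}-2x_e^2).
\]
Integration and \eqref{eq:M} yield \eqref{eq:Q}.
\end{proof}

Small values of $q$ need a separate bound on $h$.

\begin{lemma}\label{lem:smallq}
If $q\le n^{1/3}$, then $V(h>6)$ is negligible, $h\le Cn$, and $\E w_e^2\le C/n$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Let $\lambda$ be uniform on $K^*$, with covariance $\Sigma$, and put $t^{q+2}=\int|v|^{q+2}d\lambda$. Under the probability $\lambda_q\propto|v|^q\lambda$, the direction of $v$ has law $V$. Theorem~\ref{thm:kls} and \eqref{eq:iso} give
\[
\Var_\lambda|v|^{1+q/2}\le C\log n\,(1+q)^2\frac{\tr\Sigma}n\int|v|^qd\lambda=o(t^{q+2}).
\]
Hence $\Omega=\{1/2\le(|v|/t)^{q+2}\le2\}$ has $\lambda$-measure at least $9/10$. It follows that $t^q/3\le\int|v|^qd\lambda\le t^q$, and \eqref{eq:iso} gives $\int_\Omega v_e^2d\lambda\le4t^2/n$. So $\lambda(|v_e|\le4t/\sqrt n)\ge1/2$, and log-concavity gives $\Sigma\le Ct^2I/n$.

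By exponential concentration, $\lambda(|v|\le t/2)$ is negligible. The same then holds for $\lambda_q(|v|\le t/2)$ and for $V(h\ge2/t)$. Moreover,
\[
1=1/\E h^2\le\E|y|^2\le2\int|v|^2d\lambda_q\le6t^2.
\]
This proves the first assertion.

If $h$ is maximal at $e$, then $y_e\le1/\max h$. Since $\E y=0$, we have $\E|y_e|\le2/\max h$. Therefore $1/n\le\E|\xi_e|\le12/\max h+1/(2n)$. The last assertion follows from the first two and \eqref{eq:iso}.
\end{proof}

We now normalize by $M$. Set
\[
B=M^{-1},\qquad\tilde x=B^{1/2}x,\qquad\tilde z=B^{1/2}z,\qquad\tilde y=M^{1/2}y,\qquad\tH=B^{1/2}HB^{1/2},
\]
and define the deficit
\begin{equation}\label{eq:eps}
\eps=1-\frac1n\tr B,\qquad\delta=\sqrt n\,\eps.
\end{equation}

\begin{proposition}\label{prop:apriori}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $M\ge(1-n^{-1/3})I$, $\|n\E\,\tilde x\otimes\tilde x-I\|=o(1)$ and $\sqrt n\,|\E\tilde x|=o(1)$.
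\item $0\le\eps\le1$, $\E|\tilde z|^2\le3\eps$, $|\E\,\tilde x\cdot\tilde z|\le2\eps$ and $\tr|I-B|\le2n\eps$.
\item $(2\sqrt n)^{-1}\le|\tilde y|\le2\sqrt n$, $\tr M^{1/2}\le n(\E|\tilde y|^2)^{1/2}$, $\|M\|\le n^C$ and $n^{-C}\le h\le n^C$.
\end{enumerate}
In particular, $h$ is constant if $\eps=0$.
\end{proposition}

\begin{proof}
(i) By \eqref{eq:iso}, $|\E w_e|\le n^{-1/2}$, so $|\E x_e|\le qn^{-1/2}/(n-1)$. Applying \eqref{eq:lbm} to $x_e$ gives $q\E x_ez_e\ge-(n-1)(\E x_e)^2$. Thus $\E x_ez_e\ge-2q/n^2$ and $\E x_e^2\le(M_{ee}+1)/n$. If $q\le2$, Lemma~\ref{lem:smallq} also gives $\E z_e^2\le C(M_{ee}+1)/n$. In all cases \eqref{eq:M} now yields $M_{ee}\ge1-n^{-1/3}$ and $|\E x_ez_e|\le CM_{ee}/n$. This proves (i). We also obtain
\begin{equation}\label{eq:wsmall}
M_{ee}\le1\quad\Longrightarrow\quad\E w_e^2=o(1).
\end{equation}
For $q\le n^{1/3}$ this is Lemma~\ref{lem:smallq}. For larger $q$, \eqref{eq:M} gives $(q-2)\E z_e^2\le1$.

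(ii) Work in an eigenbasis of $M$. Put $d_i=1-B_{ii}$, $m_1=\E\,\tilde x\cdot\tilde z$ and $m_2=\E|\tilde z|^2$. By \eqref{eq:M} and the sign of \eqref{eq:Q},
\[
n\eps=\sum d_i=(n+2)m_1+(q-2)m_2,\qquad d_i\ge-3\E\tilde z_i^2.
\]
Multiply \eqref{eq:second} by $B_{ii}$ and sum. Using $\sum\E w_i^2=1$ and \eqref{eq:wsmall}, we find
\[
(n+q-2)(m_2-m_1)=\sum d_i(1-n\E w_i^2)\le\sum d_i^++n\sum d_i^-\E w_i^2\le n\eps+o(n)m_2.
\]
Since $(n+2)m_1\le n\eps+2m_2$, this gives $(1-o(1))m_2\le(2+o(1))\eps$. All the assertions of (ii) follow.

(iii) The law of $\tilde x$ is the cone measure of $\widetilde K=B^{1/2}K$. By (i), $\widetilde K$ lies between $(2\sqrt n)^{-1}\B$ and $2\sqrt n\,\B$. This bounds $\tilde y\in\partial\widetilde K^*$. By \eqref{eq:iso}, $\tr M^{1/2}=n\E\,M^{1/2}\xi\cdot\xi\le n\E\,h|\tilde y|$. The remaining bounds follow.
\end{proof}

\section{Comparison with the Gaussian measure}\label{sec:gauss}

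Let $\chi$ be independent of $\xi$ and distributed as $|g|$. Put
\[
\phi(v)=\tfrac12h(B^{1/2}v)^2,\qquad Y=\chi\tilde y,\qquad X=\chi\tilde x=\nabla\phi(Y),\qquad U=q\tilde z/\chi.
\]
Let $\nu\propto e^{-\phi}$, and let $\mu$ and $\pi$ be the laws of $Y$ and $X$. We regard $y$ and $\tilde y$ as functions of the direction of $Y$, so they are also defined under $\nu$. Then
\begin{equation}\label{eq:rho}
\mu=\rho\,\nu,\qquad\rho=(|y|/\varrho)^q,\qquad\varrho^q=\int|y|^qd\nu,\qquad\nabla\log\rho=-U.
\end{equation}
By Proposition~\ref{prop:apriori}(iii), $|\log\rho|\le Cq\log n$.

Since $D^2\phi=\tH$ has determinant proportional to $\rho$ and $\phi^*(X)=\phi(Y)$, we have $\pi\propto e^{-\phi^*}$. Thus $\nu$ and $\pi$ are log-concave. The mean of $\phi$ under $\mu$ and under $\nu$, and that of $\phi^*$ under $\pi$, all equal $n/2$. The score of $\mu$ is $-(X+U)$. Proposition~\ref{prop:apriori} and \eqref{eq:M} give
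\begin{equation}\label{eq:XU}
\E|X|^2=n+\tO(\delta),\qquad\E|X+U|^2=n+\tO(\delta),\qquad|\E X|^2\le\E|U|^2\lesssim\eps.
\end{equation}
Moreover, $\E Y=0$, $\E X=o(1)$, and the covariance of $X$ is $I+o(1)$. We write $b$ for the barycenter of $\nu$.

\subsection{Entropy estimates}

\begin{proposition}\label{prop:entropy}
The entropies of $\mu,\nu,\pi$ are all $\Ent\gamma+\tO(\delta)$. Moreover,
\[
D(\pi\|\gamma)\lesssim\delta,\qquad|b|\lesssim\delta+\sqrt\delta,\qquad|b|\,|\E X|\lesssim\delta,
\]
and for every $a\in\R^n$,
\begin{equation}\label{eq:laplace}
\Lambda_\pi(a)\le\Lambda_\nu^*(a)+\tO(\delta).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The square root of the Hessian.}
At a given point choose coordinates in which $\tH$ is diagonal, with eigenvalues $\lambda_i$. Then
\[
\sum_{i,j}\Gamma\bigl((\tH^{1/2})_{ij}\bigr)=\sum_{i,j,k}\frac{\phi_{ijk}^2}{\lambda_k(\sqrt{\lambda_i}+\sqrt{\lambda_j})^2}\le\sum_{i,j,k}\frac{\phi_{ijk}^2}{\lambda_j\lambda_k}.
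\]
The last sum is the contraction of $Q$ with $B$. By \eqref{eq:Q} and Proposition~\ref{prop:apriori}(ii), its mean is at most $Cqn\eps$. Put $N=\E\tH^{1/2}$. Since $\E\tH=I$, we have $0\le N\le I$, and \eqref{eq:lbm} gives
\begin{equation}\label{eq:sqrt}
\E\|\tH^{1/2}-I\|_{HS}^2=2(n-\tr N)\le2(n-\tr N^2)\le Cq\eps.
\end{equation}

\step{Step 2. The determinant.}
We first prove the crude bound
\begin{equation}\label{eq:crude}
\E\tr(\tH+\tH^{-1}-2I)=n(\E|\tilde y|^2-1)\le n^C\eps.
\end{equation}
The equality is Lemma~\ref{lem:moments}. We have $\|M-I\|\le n^C\eps$ and $\E|y|^2-1=\E(h^2-1)^2/h^2$. It therefore suffices to show that $\Var h^2\le n^C\eps$. Write $f=dV/d\sigma=(h_0/h)^{n+q}$. The Poincar\'e inequality for $\sigma$ gives
\[
\E\min(1,\log^2f)\le C\int(\sqrt f-1)^2d\sigma\le C\Var_\sigma\sqrt f\le n^C\E|z|^2\le n^C\eps.
\]
Since $|h^2-h_0^2|\le n^C\min(1,|\log f|)$, this proves \eqref{eq:crude}.

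For each fixed $k$ and all $\lambda>0$,
\[
\lambda-1-\log\lambda\le C_k\log n\,(\sqrt\lambda-1)^2+n^{-k}(\lambda+\lambda^{-1}-2),
\]
as is seen by separating the case $\lambda<n^{-2k-1}$. With \eqref{eq:sqrt} and \eqref{eq:crude}, this gives $-\E\log\det\tH\lesssim\delta$.

\step{Step 3. The entropies.}
Let $\zeta=Y-X-U$ be the gradient of $\log(d\mu/d\gamma)$. The logarithmic Sobolev inequality says that
\begin{equation}\label{eq:lsi}
\tfrac12\E|\zeta|^2-D(\mu\|\gamma)=\tfrac12(\E|X+U|^2-n)+\Ent\mu-\Ent\gamma\ge0.
\end{equation}
Thus $\Ent\mu\ge\Ent\gamma-\tO(\delta)$. Next, $\Ent\nu=\Ent\mu+D(\mu\|\nu)$ and $\Ent\pi=\Ent\mu+\E\log\det\tH$. So the same lower bound holds for $\nu$ and $\pi$. With \eqref{eq:XU}, it gives $D(\pi\|\gamma)\lesssim\delta$ and $\Ent\pi=\Ent\gamma+\tO(\delta)$.

Given $a$, choose $v$ with $\nabla\Lambda_\nu(v)=a$. Apply Theorem~\ref{thm:santalo} to
\[
f_1(y')=e^{-\phi(y'+a)+v\cdot y'},\qquad f_2(x')=e^{-\phi^*(x'+v)+a\cdot(x'+v)}.
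\]
We obtain
\begin{equation}\label{eq:santalo}
\Lambda_\pi(a)\le\Lambda_\nu^*(a)+2\Ent\gamma-\Ent\nu-\Ent\pi,
\end{equation}
which proves \eqref{eq:laplace}. The inequality $e^t\ge1+t+t_+^2/2$ and convexity of $\Lambda_\pi$ give
\begin{equation}\label{eq:lowerlaplace}
\Lambda_\pi(a)\ge a\cdot\E X+c\min(|a|^2,|a|).
\end{equation}
Take $a=b$, where $\Lambda_\nu^*(b)=0$. Since $\E X=o(1)$ and $|\E X|^2\lesssim\delta$, we get $|b|^2\lesssim\delta$ if $|b|\le1$, and $|b|\lesssim\delta$ otherwise. In both cases $|b|\,|\E X|\lesssim\delta$. Finally, \eqref{eq:santalo} at $a=b$ gives $\Ent\mu\le\Ent\nu\le\Ent\gamma+\tO(\delta)$.
\end{proof}

For $s\ge1$ put $T_s=\{a:\Lambda_\nu^*(a)\le s\}$.

\begin{lemma}\label{lem:width}
Every $a\in T_s$ satisfies $|a|\le Cs+\tO(\delta)$. Every finite set $\mathcal A\subset T_s$ satisfies
\[
\E\max_{a\in\mathcal A}g\cdot a\lesssim s+\delta+\log|\mathcal A|.
\]
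\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:laplace} and \eqref{eq:lowerlaplace}. Also
\[
\E\max_{a\in\mathcal A}X\cdot a\le\log\sum_{a\in\mathcal A}e^{\Lambda_\pi(a)}\le\log|\mathcal A|+s+\tO(\delta).
\]
Centering $X$ changes the left side by at most $\max|a|$. Since the covariance of $X$ is at least $I/2$, Theorem~\ref{thm:bk} gives the second assertion.
\end{proof}

\subsection{Marginals of the polar measure}

Set $R=(1-2\eta)\sqrt{\log n}$.

\begin{proposition}\label{prop:polar}
We have $D(\nu\|\gamma)\lesssim\delta+\delta^2$. There is a subspace $G$ of codimension $\lesssim n^{1-\eta}\eps$ such that
\begin{equation}\label{eq:tail}
\nu\{v:v\cdot e\ge u\}\le e^{-R(u-\sqrt{\log n})}\qquad(e\in G,\ |e|\le1,\ u\in\R).
\end{equation}
\end{proposition}

\begin{proof}
Let $Y'$ have law $\nu$, and let $\sigma_i^2$ be the eigenvalues of its covariance $\Sigma$. Let $E_1$ be spanned by the eigenvectors with $\sigma_i\ge(\log n)^{C_0}$, where $C_0$ is chosen below. Put $E_0=E_1^\perp$, $k=\dim E_1$ and $\Theta=\sum_{E_1}\sigma_i$. Subscripts $0$ and $1$ denote the corresponding projections.

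\step{Step 1. The long directions.}
We claim that $k\le\Theta\lesssim\delta$. Assume $k\ge1$, and partition $E_1$ into unit cubes. Call a cube heavy if $Y'_1$ belongs to it with probability at least $n^{-Ck}$. Since $|Y'|\le2\sqrt n\,\chi$, a suitable $C$ makes the heavy cubes carry probability $1-o(1)$. Let $\mathcal A$ consist of $b$ and the conditional means of $Y'$ on the heavy cubes. By \eqref{eq:gibbs}, $\mathcal A\subset T_s$ with $s=Ck\log n$, and $\log|\mathcal A|\le s+1$.

Put $W=\Sigma^{-1/2}(Y'-b)$. If $Y'_1$ is in a heavy cube, some $a\in\mathcal A$ has $|a_1-Y_1'|\le\sqrt k$. The nonnegative variable $W\cdot(Y'-b)_1$ has mean $\Theta$ and $L^2$ norm at most $C\Theta$. Theorem~\ref{thm:bk} and Lemma~\ref{lem:width} give
\[
\Theta/2-k\le\E\max_{a\in\mathcal A}W\cdot(a-b)_1\lesssim\E\max_{a\in\mathcal A}g\cdot a\lesssim k+\delta.
\]
The implied power of $\log n$ does not depend on $C_0$. Since $\Theta\ge k(\log n)^{C_0}$, the claim follows for large $C_0$.

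\step{Step 2. The remaining directions.}
Put $Z=(Y'-b)_0$ and $\Delta=Z-g_0$. Couple $Y',g,X$ so that both $(Z,g_0)$ and $(X,g)$ are optimal for $W_2$. Talagrand's inequality gives $\E|X-g|^2\lesssim\delta$. In every coupling,
\[
\E X\cdot Y'\le\E\phi^*(X)+\E\phi(Y')=n.
\]
Hence $\E X_0\cdot Z\le n+|b|\,|\E X|+2\Theta$. Also
\[
2\E(g-X)_0\cdot g_0=n-k-\E|X_0|^2+\E|(g-X)_0|^2\lesssim\delta.
\]
It follows that
\[
\mathcal C:=\E g_0\cdot Z-(n-k)\lesssim\delta+(\delta\,\E|\Delta|^2)^{1/2}.
\]
Subadditivity of entropy gives $\Ent Z\ge\Ent g_0-\tO(\delta)-\sum_{E_1}\log\sigma_i$. Therefore
\[
2D(Z\|g_0)-\E|\Delta|^2=2\mathcal C-2(\Ent Z-\Ent g_0)\lesssim\delta+(\delta\,\E|\Delta|^2)^{1/2}.
\]
By Theorem~\ref{thm:kls}, the Poincar\'e constant of $Z$ is $\lesssim1$. Lemma~\ref{lem:fil} now gives $\E|\Delta|^2\lesssim\delta$, and so $\mathcal C\lesssim\delta$. Consequently
\[
\E|Y'|^2-n\le\E|\Delta|^2+2\mathcal C+\Theta^2+|b|^2\lesssim\delta+\delta^2.
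\]
With Proposition~\ref{prop:entropy}, this bounds $D(\nu\|\gamma)$.

\step{Step 3. The tails.}
Let $G\subset E_0$ be spanned by the eigenvectors of $\E\,\Delta\otimes\Delta$ with eigenvalue at most $n^{-1/2+\eta}$. If $|b|>1$, intersect $G$ with $b^\perp$; in that case $1\lesssim\delta$. The codimension is $\lesssim\delta n^{1/2-\eta}$, as required.

For a unit vector $e\in G$, Chebyshev's inequality gives
\[
\mathbb P(g_e\ge u+2)-n^{-1/2+\eta}\le\mathbb P(Y'_e\ge u)\le\mathbb P(g_e\ge u-2)+n^{-1/2+\eta}.
\]
Hence the convex function $-\log\mathbb P(Y_e'\ge u)$ equals $(1+o(1))u^2/2$ at $u=R$ and at $u=(1-3\eta/2)\sqrt{\log n}$. Beyond the second point its slope is therefore at least $R$. This proves \eqref{eq:tail} for unit vectors. The case $|e|<1$ follows, since the bound is trivial for $u\le0$.
\end{proof}

\begin{corollary}\label{cor:bounded}
Outside an event of negligible probability, $|Y|\lesssim\sqrt n$ and $|\tilde y|\lesssim1$. Consequently $\E|Y|^2\lesssim n$ and $\tr M^{1/2}\lesssim n$.
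\end{corollary}

\begin{proof}
Apply \eqref{eq:gibbs} and Lemma~\ref{lem:width} to $\nu$ conditioned on a half-space. This gives $\nu\{v_e\ge u\}\le e^{-cu+\tO(\delta)+1}$ for every unit vector $e$. By Proposition~\ref{prop:polar}, $\int|v|^2d\nu\lesssim n$. Theorem~\ref{thm:paouris} with $m=\sqrt n(\log n)^3$ shows that $|v|\lesssim\sqrt n$ outside a set of $\nu$-measure $e^{-m}$. Since $\rho\le e^{Cq\log n}$, this set is negligible for $\mu$. The other assertions follow from Proposition~\ref{prop:apriori}(iii).
\end{proof}

\section{The cost of concentration}\label{sec:spikes}

For an ellipsoid, $Y=X$. We first show that in general $Y-X$ stays near a small set. Put $r=n^{1/2-\eta/4}$.

\begin{lemma}\label{lem:net}
There is a set $\mathcal N\subset\R^n$ with at most $\exp(n^{1/4})$ points such that
\[
\mathbb P\bigl(\dist(Y-X,\mathcal N)>4r\bigr)\le n^{-\eta}\eps+\text{a negligible term}.
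\]
\end{lemma}

\begin{proof}
Let $g'$ be an independent Gaussian vector and put
\[
Y_\tau=\sqrt\tau\,Y+\sqrt{1-\tau}\,g',\qquad\zeta_\tau=\E[\zeta\mid Y_\tau].
\]
The score of $Y_\tau$ relative to $\gamma$ is $\sqrt\tau\,\zeta_\tau$. De Bruijn's formula therefore gives, as in \cite{ELS},
\[
\tfrac12\E|\zeta|^2-D(\mu\|\gamma)=\frac12\int_0^1\E|\zeta-\zeta_\tau|^2d\tau.
\]
The left side is $\lesssim\delta$ by \eqref{eq:lsi}, and the integrand is nonincreasing. Fix $\tau=n^{-2/5}$. Then $\E|\zeta-\zeta_\tau|^2\lesssim n^{9/10}\eps$. With \eqref{eq:XU}, we get $|Y-X-\zeta_\tau|\le2r$ outside an event of probability at most $n^{-\eta}\eps$.

Let $\mu'$ be the conditional law of $Y$ given $Y_\tau$, and let $a$ be its barycenter. Computing the score of $Y_\tau$ directly gives
\begin{equation}\label{eq:tweedie}
\zeta_\tau=(a-\sqrt\tau\,Y_\tau)/(1-\tau).
\end{equation}
Put $\tau'=\tau/(1-\tau)$. Bayes' formula, Jensen's inequality and $\E Y=0$ give
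\[
\log\frac{d\mu'}{d\mu}(Y)\le\sqrt{\tau'}\,g'\cdot Y+\frac{\tau'}2\bigl(|Y|^2+\E|Y|^2\bigr).
\]
The right side has second moment at most $n^C$. By Corollary~\ref{cor:bounded}, it is $\lesssim n^{3/5}$ outside a negligible event. Conditioning on $Y_\tau$ and using Markov's inequality, we find $D(\mu'\|\mu)\lesssim n^{3/5}$ outside a negligible event. Since $\log\rho\lesssim\sqrt n$, \eqref{eq:gibbs} then gives $a\in T_s$ with $s=n^{3/5}(\log n)^C$. Lemma~\ref{lem:width} and \eqref{eq:tweedie} show that $|\zeta_\tau-a|\le r$ outside a negligible event.

Let $\mathcal N$ be a maximal $r$-separated subset of $T_s$. Suppose that it had more than $\exp(n^{1/4})$ points, and keep $\lceil\exp(n^{1/4})\rceil$ of them. Sudakov's inequality and Lemma~\ref{lem:width} would give $rn^{1/8}\lesssim n^{3/5}$, which is false.
\end{proof}

Since $M$ may have some large eigenvalues, we truncate it. Define
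\[
A=\min(M,n^{\eta/4}I),\qquad t=\bigl(|A^{1/2}y|^2-1\bigr)_+^{1/2},
\]
where the minimum is taken on eigenvalues. Note that $t\le|\tilde y|$. The function $t$ is the height of the spike at $\xi$.

\begin{proposition}\label{prop:cost}
The inequality
\begin{equation}\label{eq:cost}
\log\rho\ge R\sqrt n\,\bigl(t-n^{-\eta/10}\bigr)
\end{equation}
holds outside a set of $V$-measure at most $n^{-\eta/5}\eps$ plus a negligible term.
\end{proposition}

\begin{proof}
Put $S=A^{1/2}B^{1/2}\le I$. Let $P$ be the orthogonal projection onto $\{v:Sv\in G\}$ and let $P^\perp=I-P$. For $a\in\mathcal N$ define
\[
u_a=|PSa|,\qquad e_a=SPSa/u_a,
\]
with $e_a=0$ if $u_a=0$. Then $e_a\in G$, $|e_a|\le1$ and $a\cdot e_a=u_a$. Couple $X$ optimally with $g$.

\step{Step 1. Isotropy keeps the spikes in the good directions.}
By \eqref{eq:iso} and Proposition~\ref{prop:polar},
\[
\E|P^\perp A^{1/2}\xi|^2\le n^{\eta/4-1}\operatorname{rank}P^\perp\lesssim n^{-3\eta/4}\eps.
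\]
Now $SY=\chi|y|A^{1/2}\xi$ and $\chi|y|\le2|Y|$. Corollary~\ref{cor:bounded} gives $|P^\perp SY|\le r$ outside an event of probability $\tO(n^{-\eta/4}\eps)$ plus a negligible term.

\step{Step 2. The height of a spike.}
We use Step~1, Lemma~\ref{lem:net}, the bound $\E|X-g|^2\lesssim\delta$ and Gaussian tail estimates. Outside an event of the size allowed in the statement, there is $a\in\mathcal N$ such that
\[
|Y-g-a|\le5r,\qquad|P^\perp SY|\le r,\qquad|g\cdot e_a|\le r,\qquad|Y|\lesssim\sqrt n,
\]
and both $|g|^2$ and $\chi^2$ are within $r\sqrt n$ of $n$. On this event $|a|\lesssim\sqrt n$ and
\[
\chi^2|A^{1/2}y|^2=|SY|^2\le|PS(g+a)|^2+\tO(r\sqrt n)\le n+u_a^2+\tO(r\sqrt n).
\]
Thus
\begin{equation}\label{eq:height}
u_a\ge\sqrt n\,\bigl(t-\tO(n^{-\eta/8})\bigr),\qquad Y\cdot e_a\ge u_a-6r.
\end{equation}

\step{Step 3. The union bound.}
For each $a\in\mathcal N$, \eqref{eq:rho} and \eqref{eq:tail} give
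\[
\mu\bigl(Y\cdot e_a\ge u_a-6r,\ \log\rho\le R(u_a-8r)\bigr)\le e^{R(u_a-8r)}e^{-R(u_a-7r)}\le e^{-r}.
\]
The sum over $\mathcal N$ is negligible. Off these events, \eqref{eq:height} implies \eqref{eq:cost}.
\end{proof}

\section{Uniqueness and nonuniqueness}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:unique}}

\begin{proof}
By Proposition~\ref{prop:apriori} it suffices to exclude $\eps>0$. Put
\[
\ell=n^{-\eta/20},\qquad F=\log\frac{|y|^2}{1-\eps},\qquad z_0=\log\frac{|\widetilde K^*|}{\omega_n}=\Ent\nu-\Ent\gamma=\tO(\delta).
\]

\step{Step 1. The deficit is small.}
Under $\nu$, the direction $\xi$ has density $|y|^n\omega_n/|K^*|$ with respect to $\sigma$. Jensen's inequality and nonnegativity of relative entropy give
\begin{equation}\label{eq:varrho}
\log\varrho\ge\int\log|y|\,d\nu\ge\frac1n\log\frac{|K^*|}{\omega_n}=\frac{z_0}n-\frac1{2n}\log\det M.
\end{equation}
By \eqref{eq:iso} and concavity of the logarithm, $\E\log|A^{1/2}\xi|\ge\frac1{2n}\log\det A$. Hence
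\begin{equation}\label{eq:neutral}
\E\log|y|+\frac1{2n}\log\det A\le\E\log|A^{1/2}y|\le\frac12\E\log(1+t^2)\le\frac{\E t}\kappa.
\end{equation}
Corollary~\ref{cor:bounded} gives
\[
0\le\log\det M-\log\det A\le2n^{-\eta/8}\tr M^{1/2}\lesssim n^{1-\eta/8}.
\]
Therefore $\E\log\rho\le q(\E t/\kappa+n^{-\eta/10})$.

On the other hand, $|\log\rho|\lesssim\sqrt n$ everywhere, and $t\lesssim1$ off a negligible set. Integrating \eqref{eq:cost} gives
\[
\E\log\rho\ge R\sqrt n\,(\E t-2n^{-\eta/10}).
\]
Since $\beta<(1-2\eta)\kappa$, we conclude that $\E t\le Cn^{-\eta/10}$. Also $\E\log|y|\ge0$, because $\E h^2=1$. Now \eqref{eq:neutral}, \eqref{eq:varrho} and the inequality of arithmetic and geometric means give
\begin{equation}\label{eq:small}
\eps\le\frac1n\log\det M\le Cn^{-\eta/10},\qquad\log\varrho\ge-Cn^{-\eta/10}.
\end{equation}

\step{Step 2. The tail of $F$.}
Since $A\ge(1-n^{-1/3})I$, we have $\log|y|\le\frac12\log(1+t^2)+n^{-1/3}$. By \eqref{eq:small}, $\log\rho\le q(t/\kappa+Cn^{-\eta/10})$ everywhere. Wherever \eqref{eq:cost} holds, this forces $t\le Cn^{-\eta/10}$ and hence $F\le\ell$. Thus
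\begin{equation}\label{eq:Ftail}
V(F>\ell)\le n^{-\eta/5}\eps+\text{a negligible term}.
\end{equation}

\step{Step 3. The deficit is carried by the tail.}
We prove that
\begin{equation}\label{eq:closing}
\eps\le2V(F>\ell).
\end{equation}
Write $D_\nu=D(\nu\|\gamma)$. By Proposition~\ref{prop:polar} and \eqref{eq:small}, $D_\nu/n\lesssim n^{-\eta/10}\eps$.

The set $\{h>6\}$ is negligible. For $q\le n^{1/3}$ this is Lemma~\ref{lem:smallq}. For larger $q$ it follows from $V(|y|\le\varrho/2)\le2^{-q}$ and \eqref{eq:small}. Hence $\E\,w\otimes w$ and $\E\,\tilde z\otimes\tilde z$ are at most $CI/n$. By Talagrand's inequality, the covariance $\Sigma$ of $\nu$ is at most $2I$ plus a nonnegative matrix of trace at most $4D_\nu$. Theorem~\ref{thm:kls} and \eqref{eq:rho} give
\begin{equation}\label{eq:hellinger}
\int(\sqrt\rho-1)^2d\nu\le2\Var_\nu\sqrt\rho\lesssim\E\,\Sigma U\cdot U\lesssim\E|\tilde z|^2+D_\nu/n\lesssim\eps.
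\end{equation}

Put $f=\min(F,\ell)$ and $\Psi(F)=f/(1-f/(2\ell))$. Maximizing over $\sqrt\rho$ shows that $\rho f\le2\ell(\sqrt\rho-1)^2+\Psi(F)$. Since $\eps=\E(1-e^{-F})$, we obtain from \eqref{eq:hellinger}
\[
\eps\le V(F>\ell)+\E f\le V(F>\ell)+o(\eps)+\int\Psi(F)\,d\nu.
\]
It remains to bound the last integral by $o(\eps)$. The function $\Psi$ is nondecreasing and satisfies $\Psi(s)\le s+\omega(s)$, where $\omega(s)=\min(s^2/\ell,|s|)$.

Under $\nu$, the direction $\theta=\tilde y/|\tilde y|$ has density $e^u$ with respect to $\sigma$, where $u=n\log|\tilde y|-z_0$. Its relative entropy is at most $D_\nu$, so
\begin{equation}\label{eq:u}
c\int\min(u^2,|u|)\,d\nu\le\int(u-1+e^{-u})\,d\nu=\int u\,d\nu\le D_\nu.
\end{equation}
Let $N=B/(1-\eps)-I$ and $k(\theta)=N\theta\cdot\theta$. Then $\tr N=0$, $\|N\|\le2$ and $\|N\|_{HS}^2\le Cn\eps$. We have $F\le F_1+k$ with $F_1=2(u+z_0)/n$, and therefore
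\[
\Psi(F)\le F_1+4\omega(F_1)+k+4\omega(k).
\]
By \eqref{eq:u} and $n\ell\ge1$, the first two terms have integral at most $C(D_\nu+|z_0|)/n=o(\eps)$.

For the last two, Talagrand's inequality on the sphere couples $\theta$ with $\theta_0\sim\sigma$ so that $\E|\theta-\theta_0|^2\le CD_\nu/n$. Then
\[
\E|k(\theta)-k(\theta_0)|\le2\E|N\theta_0||\theta-\theta_0|+2\E|\theta-\theta_0|^2\le C\sqrt{\eps D_\nu/n}+CD_\nu/n=o(\eps).
\]
Finally, $\omega$ is $2$-Lipschitz, $\int k\,d\sigma=0$ and $\int\omega(k)\,d\sigma\le C\eps/(n\ell)$. This proves \eqref{eq:closing}.

\step{Step 4. The deficit vanishes.}
By \eqref{eq:Ftail} and \eqref{eq:closing}, $\eps$ is negligible. The quantities $\|M-I\|$, $|z_0|$ and $D_\nu$ are at most $n^C\eps$. By \eqref{eq:varrho}, $\rho\le2|\tilde y|^q$. Moreover, $F>\ell$ implies $|\tilde y|>1+\ell/3$.

Let $\lambda$ be uniform on $\widetilde K^*$. The symmetric difference of $\widetilde K^*$ and $\B$ has volume $\omega_n\int|e^{u+z_0}-1|\,d\sigma$. By Pinsker's inequality, $\lambda$ is therefore at negligible total variation distance from the uniform probability on $\B$. Fix a large constant $m$. Concentration on $\B$ verifies the hypothesis of Theorem~\ref{thm:milman} with $v=n^{-m}$ and radius $C\sqrt{m\log n/n}$. For suitable $m$ we obtain
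\[
\lambda^+(S)\ge R_1\lambda(S)\quad\text{if }\lambda(S)\le n^{-m},\qquad R_1=4\kappa\sqrt{n\log n}\ge4q.
\]

Apply this to the sets $S=\{|\cdot|>s\}$. By \eqref{eq:u},
\[
\lambda(|\cdot|>e^{2/n})\le\nu(u>1)\le n^C\eps.
\]
Integration gives $\lambda(|\cdot|>s)\le n^C\eps\,e^{-R_1(s-e^{2/n})}$ for $s\ge e^{2/n}$. The outer fraction $1/n$ of each ray carries at least half of its $\lambda$-mass. Hence
\[
\nu(|\tilde y|>1+s)\le n^C\eps\,e^{-R_1s/2}\qquad(s\ge\ell/3).
\]
Since $\rho\le2e^{q(|\tilde y|-1)}$, it follows that
\[
V(F>\ell)\le n^C\eps\,e^{-R_1\ell/12}=o(\eps).
\]
This contradicts \eqref{eq:closing}. Thus $h$ is constant, and the only constant solution of \eqref{eq:main} is $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonunique}}

\begin{proof}
Consider the scale-invariant functional
\[
J(K)=|K|^{1+q/n}\int h_K^{-n-q}d\sigma
\]
on convex bodies with the symmetries of the cube.

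\step{Step 1. A maximizer.}
The John ellipsoid of such a body is a ball, so we may assume $\B\subset K\subset\sqrt n\,\B$. Hence a maximizer $K$ exists. Let $f$ be continuous and invariant, and let $K_s$ be the Wulff shape of $h_K+sf$. Since $h_{K_s}\le h_K+sf$, the function
\[
s\longmapsto|K_s|^{1+q/n}\int(h_K+sf)^{-n-q}d\sigma
\]
is maximal at zero. Aleksandrov's variational formula and averaging over the group show that the surface area measure of $K$ is a multiple of $h_K^{-n-q-1}\sigma$. This density is positive and Lipschitz. By Caffarelli's regularity theory \cite{Caf} and Schauder estimates, a multiple of $h_K$ is a smooth solution of \eqref{eq:main}. It remains to find a competitor $K_0$ with $J(K_0)>J(\B)$.

\step{Step 2. A competitor.}
Put $a=\sqrt{\log n}/(\sqrt n-n^{1/3})$ and $K_0=\B\cap[-a,a]^n$. We have
\[
\mathbb P\bigl(\|g\|_\infty\le\sqrt{\log n}\bigr)\ge(1-n^{-1/2})^n,\qquad\mathbb P\bigl(|g|\le\sqrt n-n^{1/3}\bigr)\le e^{-cn^{2/3}}.
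\]
Thus $|K_0|/\omega_n\ge\sigma(\|\xi\|_\infty\le a)\ge e^{-3\sqrt n}$.

Let $t_*$ attain the minimum in \eqref{eq:kappa}, and put $s=1-a(t_*+1/n)$. The body $K_0^*$ contains $\B$ and the point $e_1/a$. It therefore contains
\[
\bigl\{(v_1,v'):t_*\le v_1\le t_*+1/n,\ (1-1/n)s\le|v'|\le s\bigr\}.
\]
This set has volume at least $\omega_n\exp(-(t_*+o(1))\sqrt{n\log n})$, and $|v|^2\ge1+t_*^2-o(1)$ on it. Since
\[
\int h_{K_0}^{-n-q}d\sigma=\frac{n+q}{n\omega_n}\int_{K_0^*}|v|^qdv,
\]
we obtain
\[
\log\frac{J(K_0)}{J(\B)}\ge\frac q2\bigl(\log(1+t_*^2)-o(1)\bigr)-(t_*+o(1))\sqrt{n\log n}.
\]
The terms $o(1)$ do not depend on $q$. The right side is positive when $q\ge\beta\sqrt{n\log n}$, $\beta>\kappa$ and $n$ is large.
\end{proof}

\end{document}
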